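# Limits of two-dimensional elastic models with physical growth conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A physical elastic energy density is infinite when orientation is reversed and blows up under total compression. The standard $\Gamma$-convergence theory of integral functionals excludes such densities. We extend the theory to them in two dimensions, for both compressible and incompressible materials. Under two-sided growth bounds with exponent $p\ge2$, every sequence of energies has a subsequence that $\Gamma$-converges to an energy of the same type. This has several consequences: (i) The relaxed density is the quasiconvex envelope, so quasiconvex energies have minimizers. (ii) Periodic and random media homogenize, with the usual cell formula. (iii) The energies of converging body manifolds $\Gamma$-converge. The main tool is a Lipschitz truncation theorem that retains injectivity and either controls the Jacobian or preserves area exactly.

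## 1 Introduction

Macroscopic models of elastic solids are often obtained as limits. A body with many defects is replaced by a smooth Riemannian manifold, a composite by a homogeneous material, and an energy that favors microstructure by its relaxation. In each case one is given energies
$$E_j[u]=\int_\Omega W_j(x,\nabla u)\,dx,$$
and asks whether they $\Gamma$-converge to an energy of the same form.

Kupferman and Maor [KM16] studied this question for converging body manifolds, motivated by surfaces with increasingly dense dislocations. Their densities satisfy $W\le C(1+|F|^p)$. A physical density does not, since
$$W(F)=\infty\ \text{ if }\det F\le0,\qquad W(F)\to\infty\ \text{ as }\det F\to0^+. \tag{1.1}$$
They asked whether the analysis extends to such densities [KM16, Section 5, Question 2].

The difficulty is not particular to manifolds. The same upper bound underlies the classical theorems on lower semicontinuity and relaxation [AF84] and on homogenization [Bra85, Mül87, DM86]. Their proofs join two maps by a cut-off function and remove concentrations by Lipschitz truncation. Both operations destroy the constraint $\det\nabla u>0$. Polyconvex energies avoid the problem [Bal77], but polyconvexity is lost under homogenization [Bra94]. The existence of minimizers for quasiconvex densities satisfying (1.1) is Problem 1 in Ball's list [Bal02].

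Several partial results are known. Conti and Dolzmann [CD15] proved the relaxation formula under physical growth conditions, provided that the quasiconvex envelope is polyconvex. Ruf and Schäffner [RS24] proved the upper bound in incompressible homogenization, and Duerinckx and Gloria [DG16] homogenized unbounded densities with convex growth. Orientation-preserving Young measures were characterized for $p$ below the dimension [KRW16], where maps may be discontinuous. In the plane they were characterized for uniformly bi-Lipschitz [BKr16] and uniformly quasiconformal [BKa15] sequences. Lower semicontinuity in the plane was obtained in [AFG+24] under a strengthened form of quasiconvexity.

Our main result (Theorems 4.1, 4.5 and 4.6) can be summarized as follows:

> *Let $W_j$ be densities on a planar body that are uniformly comparable to $1+|F|^p+h(\det F)$, where $p\ge2$ and $h$ blows up at zero (see Definition 2.1). Then a subsequence of $E_j$ $\Gamma$-converges to an integral functional whose density satisfies the same bounds. If $W_j\to W$ in measure, the limit density is the quasiconvex envelope of $W$. For periodic or stationary ergodic media, it is given by the cell formula. The same holds under the constraint $\det\nabla u=1$.*

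No convexity is assumed. For this growth class, the result answers in two dimensions both the question of Kupferman and Maor and Ball's Problem 1. We do not treat three dimensions.

The proof replaces the two operations above by versions that respect the constraint (Theorem 3.1 and Proposition 3.3). The known approximation theorems for planar homeomorphisms [IKO11, DP14] (see the survey [Hen25]) do not provide these, since we need bounds on the Jacobian that are uniform along sequences. Instead, we discard the fine structure of the map and *redraw* it. We retain only the diameters and areas of the images of the cells of a mesh, and draw each cell as a union of thin corridors of the right area. The layout of nested corridors is adapted from the cartograms of Hamiltonian graphs in [ABF+13]. The variational part follows the blow-up and cell-problem methods of [FM92, BFM98].

In Section 2 we define the class of energies. In Section 3 we prove the truncation and gluing results. In Section 4 we prove $\Gamma$-convergence and identify the limit. Section 5 discusses applications, limitations and open questions.

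## 2 Settings

### 2.1 Definitions and notations

Throughout, $\Omega\subset\mathbb R^2$ is a bounded Lipschitz domain. Squares have sides parallel to the axes. We write $\ell(Q)$ for the side length of $Q$, $tQ$ for its concentric dilate, and $Q_r(x)$ for the open square of side $r$ centered at $x$. The average of $g$ over $Q$ is $\langle g\rangle_Q$, and $M$ is the uncentered maximal operator over squares.

We write $a\lesssim b$ if $a\le Cb$, with $C$ depending only on the growth function $\Phi$ defined below. We write $a\approx b$ if $a\lesssim b\lesssim a$.

### 2.2 Energy functionals

**Definition 2.1.** Fix $p\ge2$. A *growth function* $\Phi:\mathbb R^{2\times2}\to[1,\infty]$ is one of the following.

1. *Compressible case:* $\Phi(F)=\infty$ if $\det F\le0$, and otherwise
$$\Phi(F)=1+|F|^p+b(\det F)^q+h(\det F).$$
Here $b\ge0$ and $q>1$. The function $h:(0,\infty)\to[0,\infty)$ is convex and non-increasing, with $h(0^+)=\infty$ and $h(t/2)\le C(1+h(t))$.
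2. *Incompressible case:* $\Phi(F)=1+|F|^p$ if $\det F=1$, and $\Phi(F)=\infty$ otherwise. We then set $b=0$ and $h=0$.

Let $\mathbb D=\{\Phi<\infty\}$. The sublevel sets of $\Phi$ are compact subsets of $\mathbb D$. For $A\in\mathbb D$ we have $\Phi(AF)+\Phi(FA)\le C_A\Phi(F)$, with $C_A$ locally bounded. A map $u\in W^{1,p}$ has *finite energy* if $\Phi(\nabla u)\in L^1$.

**Definition 2.2.** Fix $0<\alpha\le\beta$. An *energy density* is a Borel function $W(x,F)$ with
$$\alpha\,\Phi(F)\le W(x,F)\le\beta\,\Phi(F). \tag{2.1}$$
It is *Carathéodory* if $W(x,\cdot)$ is continuous on $\mathbb D$. Its *energy functional* on $L^p(\Omega;\mathbb R^2)$ equals $\int_\Omega W(x,\nabla u)\,dx$ on $W^{1,p}$ and $+\infty$ elsewhere.

Adding a constant to $W$ changes nothing below, so a lower bound $\alpha\Phi-C$ is also allowed.

**Examples.**

1. The neo-Hookean density $\frac\mu2|F|^2-\mu\log\det F+\frac\lambda2(\det F-1)^2$, with $\mu,\lambda>0$.
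2. The density $\operatorname{dist}^p(F,\mathrm{SO}(2))+(\det F)^{-s}$ with $s>0$, and its multi-well versions.
3. Any density of $p$-growth restricted to $\det F=1$.
4. Let $\mathcal W(F)$ be a continuous compressible density, and let $P$ be a positively oriented frame field with $P$ and $P^{-1}$ bounded. The body $(\Omega,P)$ has the density
$$W(x,F)=\mathcal W(FP(x))/\det P(x). \tag{2.2}$$
If $\mathcal W$ is isotropic, this depends only on the reference metric $\mathfrak g=(PP^T)^{-1}$.

### 2.3 Orientation-preserving maps

Let $u\in W^{1,2}(U;\mathbb R^2)$ with $\det\nabla u>0$ a.e. We use the following standard facts [VG76; FG95, Chapter 5]. The map $u$ has a continuous representative. This representative is differentiable a.e., maps null sets to null sets, and satisfies the area formula. For a polygonal open set $G\Subset U$, almost every $y\notin u(\partial G)$ has exactly $\deg(u,G,y)$ preimages in $G$.

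**Lemma 2.3.**

1. *We have $u(G)\subset\operatorname{conv}u(\partial G)$. If $2Q\subset U$, then $\operatorname{diam}u(Q)\lesssim\ell(Q)\langle|\nabla u|\rangle_{2Q}$. Families of such maps with bounded Dirichlet integrals are locally equicontinuous.*
2. *Suppose that $\deg(u,G,\cdot)=1$ on an open set $V$ disjoint from $u(\partial G)$. Then every $y\in V$ has a non-empty connected preimage in $G$, and $\int_{G\cap u^{-1}(E)}\det\nabla u=|E|$ for Borel sets $E\subset V$.*

*Proof.* By the area formula, the degree is at least $1$ at every point of $u(G)\setminus u(\partial G)$. This gives the inclusion in Part 1. The other two claims follow by bounding the diameter by $\int|\nabla u|$ over the boundaries of concentric squares, and integrating over these squares.

A disconnected preimage could be split between two disjoint polygonal open sets whose boundaries avoid it. The total degree would then be at least $2$. The last identity is the area formula. ∎

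## 3 Truncation and gluing

### 3.1 Statements

Let $K$ be a square, and let $u\in W^{1,p}_{\rm loc}(\mathbb R^2;\mathbb R^2)$ have finite energy on $K$ and equal the identity outside $K$. With $J=\det\nabla u$, define
$$G=1+\big(M(1_K|\nabla u|)\big)^p+b\big(M(1_KJ)\big)^q+\big(M(1_Kh(J)^{1/2})\big)^2 .$$
By the maximal theorem, $\int_{\mathbb R^2}(G-1)\lesssim\int_K\Phi(\nabla u)$.

**Theorem 3.1 (Truncation).** *Let $\lambda\ge2$, $U=\{G>\lambda\}$ and $\varepsilon^2=\lambda^{2/p}|U|$. There is a bi-Lipschitz homeomorphism $v$ of $\mathbb R^2$ with*
$$\Phi(\nabla v)\lesssim\min\{G,\lambda\}\quad\text{a.e.}$$
*It equals $u$ outside an open set $X$ that satisfies $|u(X)|\lesssim\varepsilon^2$ and lies within distance $C\varepsilon$ of $K\cup U$.*

**Corollary 3.2.** *Let $\varphi_k$ be maps as above with $\sup_k\int_K\Phi(\nabla\varphi_k)<\infty$. Along a subsequence there are bi-Lipschitz maps $\psi_k$, equal to the identity outside $(1+o(1))K$, such that $|\{\psi_k\ne\varphi_k\}|\to0$ and $\Phi(\nabla\psi_k)$ is equi-integrable on $2K$.*

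*Proof.* The functions $G_k$ are bounded in $L^1(2K)$. Hence, along a subsequence, there are $\lambda_k\to\infty$ such that $\min\{G_k,\lambda_k\}$ is equi-integrable on $2K$ [FMP98]. Apply Theorem 3.1 with these levels.

Outside any neighborhood of $\overline K$ the $G_k$ are uniformly bounded, so $U_k\subset(1+o(1))K$. Since $|U_k|\to0$, equi-integrability gives $\lambda_k|U_k|\to0$. As $p\ge2$, it follows that $\varepsilon_k\to0$.

In the incompressible case $|X_k|\lesssim\varepsilon_k^2$. In the compressible case, distinguishing $J<t$ from $J\ge t$ gives $|X_k|\le C/h(t)+C\varepsilon_k^2/t$ for all small $t$. In both cases $|X_k|\to0$. ∎

**Proposition 3.3 (Gluing).** *Let $K=(-1,1)^2$, $0<\delta<1/100$ and $\Sigma=K\setminus(1-5\delta)K$. There is an $\eta=\eta(\delta)>0$ such that, for every finite-energy map $u$ on $K$ with $|u-\mathrm{id}|\le\eta$, there are finite-energy maps $v_1,v_2$ with the following properties:*

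- *$v_1=u$ on $(1-5\delta)K$ and $v_1=\mathrm{id}$ near $\partial K$;*
- *$v_2=\mathrm{id}$ on $(1-5\delta)K$ and $v_2=u$ near $\partial K$;*
- *$\int_\Sigma\Phi(\nabla v_i)\lesssim\int_\Sigma\Phi(\nabla u)$, with a constant independent of $\delta$.*

By scaling and composition, the proposition holds on any square $Q$ with the identity replaced by an affine map $a$. The hypothesis is then $|u-a|\le\eta\,\ell(Q)$. The constants are uniform for $\nabla a$ in a compact subset of $\mathbb D$.

Both results follow from a single construction, which we now state.

**Tiles.** Let $Y\subset\mathbb R^2$ be bounded and open. Take the maximal closed dyadic squares whose triples lie in $Y$. Wherever four of them meet, cut out a diamond whose half-diagonal is a quarter of the smallest of the four side lengths. The diamonds and what remains of the squares are the *tiles*.

Tiles are convex, and exactly three meet at each *vertex*, with angles at least $\pi/2$. A *side* is the common segment of two adjacent tiles. Up to similarity there are finitely many local configurations. Set
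$$\sigma(y)=\kappa\operatorname{dist}(y,\mathbb R^2\setminus Y),$$
where $\kappa>0$ is a small universal constant. On a tile $S$, $\sigma$ is comparable to $\kappa\operatorname{diam}S$.

**The mesh.** Let $f:\mathbb R^2\to\mathbb R^2$ be continuous and equal to the identity outside a bounded set, and let $X=f^{-1}(Y)$. A closed dyadic square $Q$ is *small* if
$$\max\{\ell(Q),\operatorname{diam}f(3Q)\}\le\min_{3Q}\sigma\circ f .$$
The *mesh* consists of the maximal small squares. It is a locally finite tiling of $X$.

Touching mesh squares differ in side length by a factor of at most $2$. Otherwise the triple of the parent of the smaller one would lie in the triple of the larger one, and that parent would be small. Moreover, the parent of a mesh square $Q$ is not small and $\sigma$ is $\kappa$-Lipschitz, so
$$\sigma\circ f\lesssim\ell(Q)+\operatorname{diam}f(7Q)\quad\text{on }Q. \tag{3.1}$$

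**Proposition 3.4 (Redrawing).** *Let $\nu=\varrho\,dx$, with $0<\varrho\in L^1(X)$. Assume that for every $y\in Y$:*

- **(H1)** *$f^{-1}(y)$ lies in a compact connected set $Z_y\subset f^{-1}(B(y,\sigma(y)))$.*
- **(H2)** *$\sigma(y)^2\le\nu\big(f^{-1}(B(y,\sigma(y)))\big)\le4\sigma(y)^2$.*

*In the incompressible case assume also that $\varrho=1$ and that, with the tiles made into a Borel partition of $Y$:*

- **(H3)** *$|f^{-1}(S)|-|S|=\sum_{S'}c_{SS'}$, where $S'$ runs over the tiles adjacent to $S$, $c_{SS'}=-c_{S'S}$, and $|c_{SS'}|\le|S|$.*

*Then there is a continuous map $v$ that equals $f$ outside $X$ and is a locally bi-Lipschitz homeomorphism from $X$ onto $Y$. Almost everywhere on each mesh square $Q$,*
$$|\nabla v|\lesssim1+\frac{\operatorname{diam}f(7Q)}{\ell(Q)},\qquad \langle\varrho\rangle_Q\lesssim\det\nabla v\lesssim\sup_{R\supset Q}\langle1_X\varrho\rangle_R, \tag{3.2}$$
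*where $R$ runs over squares. In the incompressible case, $\det\nabla v=1$ a.e. in $X$.*

The difference $v-f$ is continuous and vanishes outside $X$. Hence, if $f\in W^{1,p}_{\rm loc}$ and $\nabla v\in L^p(X)$, then $v\in W^{1,p}_{\rm loc}$ and $\nabla v=\nabla f$ a.e. outside $X$.

We prove Proposition 3.4 in Section 3.4, after deducing the two results from it.

### 3.2 Proofs of truncation and gluing

*Proof of Theorem 3.1.* The set $U$ is open and bounded. Let $d(x)=\operatorname{dist}(x,\mathbb R^2\setminus U)$. By Lemma 2.3, every square $R$ with $\operatorname{dist}(R,\mathbb R^2\setminus U)\lesssim\ell(R)$ satisfies
$$\operatorname{diam}u(R)\lesssim\lambda^{1/p}\ell(R). \tag{3.3}$$
For a large constant $C_1$, set
$$Y=\bigcup_{x\in U}B\big(u(x),C_1\lambda^{1/p}d(x)\big).$$
Covering $U$ by Whitney squares and using (3.3) gives $|Y|\lesssim\varepsilon^2$.

Apply Proposition 3.4 with $f=u$ and $\varrho=J$. Its hypotheses hold by Lemma 2.3, with $c_{SS'}=0$. The set $X=u^{-1}(Y)$ contains $U$. It lies within $C\varepsilon$ of $K\cup U$, because $u(K)\subset\overline K$ and $\lambda^{1/p}d\lesssim\varepsilon$.

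For $x\in U$, let $R\ni x$ be a dyadic square with $d(x)/20<\ell(R)\le d(x)/10$. On $3R$ we have $\sigma\circ u\ge\frac12\kappa C_1\lambda^{1/p}d(x)$. By (3.3), $R$ is small if $C_1$ is large enough. Therefore every mesh square $Q$ lies within $C\ell(Q)$ of a point where $G\le\lambda$.

Next, $J\le2\langle J\rangle_Q$ on at least half of $Q$. The monotonicity and doubling of $h$ thus give
$$h(\langle J\rangle_Q)\lesssim1+\langle h(J)^{1/2}\rangle_Q^2 .$$
Together with (3.2) and Lemma 2.3, this shows that $\Phi(\nabla v)\lesssim G(z)$ on $Q$, for every $z$ within $C\ell(Q)$ of $Q$. Hence $\Phi(\nabla v)\lesssim\min\{G,\lambda\}$ in $X$. Outside $X$ we have $\Phi(\nabla v)=\Phi(\nabla u)\lesssim G\le\lambda$.

Finally, $\nabla v$ takes values in a compact subset of $\mathbb D$. So $v$ is a quasiregular map of degree one, hence a homeomorphism, and its inverse has bounded gradient. ∎

*Proof of Proposition 3.3.* Let $\|\cdot\|$ be the maximum norm, and set
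$$Y=\{1-4\delta<\|y\|<1-\delta\},\qquad T=\{1-3\delta\le\|x\|\le1-2\delta\}.$$
Let $f=\mathrm{id}+\chi(u-\mathrm{id})$, where $\chi:\mathbb R^2\to[0,1]$ is Lipschitz and compactly supported in $K$.

- For $v_1$, take $\chi=1$ on the inner side of $T$ and $\chi=0$ on its outer side.
- For $v_2$, take $\chi=0$ on the inner side of $T$ and $\chi=1$ on $\{1-2\delta\le\|x\|\le1-\delta/2\}$.

Let $\varrho=1$ on $T$ and $\varrho=\det\nabla f$ on $X\setminus T$.

If $\operatorname{dist}(y,T)>\delta/4$, then $f$ coincides with $u$ or with the identity on the relevant preimages, and (H1), (H2) follow from Lemma 2.3. For the remaining $y$ we have $\sigma(y)\approx\delta$, which is much larger than $\eta$. Then (H1) holds with $Z_y=\overline{B(y,\eta)}$. The measure in (H2) equals $\pi\sigma(y)^2+O(\eta\delta)$, because $u$ moves points by at most $\eta$ and has degree one.

In the incompressible case, let $e_S=|f^{-1}(S)|-|S|$. These numbers vanish except on the $O(1/\delta)$ tiles within $\eta$ of $T$, where $|e_S|\lesssim\eta\delta$. Each of the two squares bounding $Y$ has the same preimage under $f$ as under $u$ or the identity. Hence $|X|=|Y|$ and $\sum_Se_S=0$. Routing the $e_S$ along a spanning tree of these tiles gives (H3) with $|c_{SS'}|\lesssim\eta$, which suffices if $\eta\ll\delta^2$.

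Let $v$ be given by Proposition 3.4. If $14Q$ meets $T$, then $\ell(Q)\gtrsim\delta$, so $|\nabla v|\lesssim1$ on $Q$. Otherwise $f=u$ or $f=\mathrm{id}$ on $14Q\subset\Sigma$, and $|\nabla v|\lesssim1+M(1_\Sigma|\nabla u|)$ on $Q$. By (3.2) and Jensen's inequality,
$$\int_X\Phi(\nabla v)\lesssim|\Sigma|+\int\big(M(1_\Sigma|\nabla u|)\big)^p+b\int\big(M(1_X\varrho)\big)^q+\int_Xh(\varrho)\lesssim\int_\Sigma\Phi(\nabla u).$$
In the first case take $v_1=v$. In the second take $v_2=v$ on $\{\|x\|\le1-\delta/2\}$ and $v_2=u$ elsewhere. ∎

### 3.3 Maps with constant Jacobian

A *polygonal disc* is a disc obtained by gluing finitely many Euclidean triangles along their edges, with its intrinsic metric. Part 1 of the next lemma is known (see [HP04]); we include the short proof.

**Lemma 3.5.** *Let $D,D'$ be polygonal discs, and let $L\ge1$.*

1. *Consider two densities on $D$ of equal mass, constant on each triangle, with values in $[1/L,L]$. One is pushed forward to the other by a piecewise-affine homeomorphism that fixes $\partial D$.*
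2. *Every $L$-bi-Lipschitz homeomorphism $\partial D\to\partial D'$ extends to a homeomorphism $D\to D'$ with constant Jacobian.*

*These homeomorphisms are bi-Lipschitz, with constants depending only on $L,D,D'$.*

*Proof.* 1. Suppose first that $D$ consists of two triangles. After an area-preserving shear of one of them, the segment joining the two apexes bisects the common edge. Slide the midpoint of that edge along this segment, keeping the other vertices fixed. The resulting map has constant Jacobian on each of the two triangles. For a suitable displacement it pushes a given density to the uniform one. Composing one such map with the inverse of another proves the claim.

In general, transfer mass in this way along a spanning tree of adjacent triangles. Use a bounded number of rounds, each small enough to keep the densities in $[1/(2L),2L]$.

2. By Part 1, $D$ and $D'$ admit bi-Lipschitz maps of constant Jacobian onto a square. The square admits a $1$-homogeneous such map onto the unit disc. So we may assume that both are the unit disc.

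After an isometry, the boundary map is $\vartheta\mapsto\vartheta+k(\vartheta)$ on $\mathbb R/\mathbb Z$, with $k(0)=0$. Using the intermediate maps $\mathrm{id}+\frac iNk$, write it as a composition of boundedly many maps of the same form with $\|k'\|_\infty\le\epsilon$, for a small universal $\epsilon$. It suffices to extend one of these.

In the coordinates $(\vartheta,t)$, with $t=1-|x|^2$, area is proportional to $d\vartheta\,dt$. Let $k_t$ be the mollification of $k$ at scale $t$. Set $g(\vartheta,t)=\chi(t)\,t\,k_t(\vartheta)$, where $\chi$ is smooth, $\chi=1$ near $0$ and $\chi=0$ for $t\ge1/2$. All second derivatives of $g$ are $O(\epsilon)$, and $\nabla g=(0,k)$ at $t=0$. Hence
$$(\vartheta,t)\mapsto(\vartheta,\,t+\partial_\vartheta g),\qquad(\vartheta,t)\mapsto(\vartheta+\partial_tg,\,t)$$
are bi-Lipschitz homeomorphisms with the same Jacobian, and both are the identity for $t\ge1/2$. The second composed with the inverse of the first is the required extension. ∎

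### 3.4 Proof of Proposition 3.4

*Mesh edges* are the segments between consecutive vertices of the mesh. A family of mesh squares is *connected* if any two of its members are joined within it by a chain of squares sharing edges.

For $E\subset Y$, let $\mathcal Q(E)$ be the family of squares that meet $\bigcup_{y\in E}Z_y$. By (H1) and smallness, the squares of $\mathcal Q(\{y\})$ are mapped into $B(y,3\sigma(y))$. They form a connected family whose union is a neighborhood of $f^{-1}(y)$. Since $f$ is proper and onto, $\mathcal Q(\{y\})$ and $\mathcal Q(\{y'\})$ share a square for $y'$ near $y$. Thus $\mathcal Q(E)$ is connected whenever $E$ is.

**Step 1: Weights.** Let $n(Q,Q')$ be the number of steps from $Q$ to $Q'$ through touching squares. For a small universal $\theta\le1/4$, set
$$w_Q=\sup_{Q'}\theta^{\,n(Q,Q')}\nu(Q').$$
Then $w_Q\ge\nu(Q)$, and touching squares have comparable weights.

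If $n(Q,Q')=n$, then $Q\cup Q'$ lies in a square of side $C2^n\ell(Q)$. Hence $w_Q/|Q|$ satisfies the bounds claimed for $\det\nabla v$ in (3.2). In the incompressible case $w_Q=|Q|$.

By (H2), $\nu(f^{-1}(S))\lesssim|S|$ for every tile. Each square is within $n$ steps of at most $C^{n+1}$ others. The squares within $n$ steps of $f^{-1}(S)$ are mapped into at most $C^{n+1}$ tiles, each of area at most $C^{n+1}|S|$. For $\theta$ small, summing over $n$ gives
$$\sum_{f(Q)\cap S\neq\emptyset}w_Q\lesssim|S|. \tag{3.4}$$

**Step 2: A copy of the tiling in the mesh.** For a vertex $z$ of the tiling, let $\Gamma_z$ be the connected graph formed by the edges of the squares in $\mathcal Q(B(z,12\sigma(z)))$. For a side $s=[z,z']$, choose a shortest path from $\Gamma_z$ to $\Gamma_{z'}$ along edges of squares in $\mathcal Q(s)$.

These paths are pairwise disjoint. Indeed, for $\kappa$ small, two of them could meet only at a mesh vertex mapped into $B(z,12\sigma(z))$, where $z$ is a common endpoint of the two sides. All edges at such a mesh vertex belong to $\Gamma_z$, so it cannot lie on a shortest path.

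In each $\Gamma_z$, join the three endpoints by a minimal tree. This is a tripod, possibly with one leg of length zero. We obtain a copy $H$ of the graph of the tiling, made of mesh edges. The copy of a side $s$ of $S$ is mapped by $f$ to within $O(\kappa)\operatorname{diam}S$ of $s$, and likewise for vertices. Here and in the rest of this step, $O(\kappa)$ has a constant independent of $\kappa$.

Let $D_S$ be the closed Jordan domain bounded by the copy of $\partial S$. The curve $f(\partial D_S)$ is homotopic to $\partial S$, up to orientation, within an $O(\kappa)\operatorname{diam}S$-neighborhood of $\partial S$.

For $y\in Y$ outside a slightly larger such neighborhood, $Z_y$ avoids $\partial D_S$. So $f^{-1}(y)$ lies either entirely inside $D_S$ or entirely outside, and $\deg(f,D_S,y)$ is $1$ or $0$ accordingly. Comparing with the winding number of $\partial S$, and using that $f(D_S)$ is connected, we find that:

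- the orientations of $\partial D_S$ and $\partial S$ correspond;
- $D_S$ contains the preimage of the part of $S$ outside that neighborhood;
- $f(D_S)$ lies within $O(\kappa)\operatorname{diam}S$ of $S$.

The copy of any other side has points mapped far from $S$, so it does not enter the interior of $D_S$. Hence the $D_S$ are distinct faces of $H$. Their union is closed in $X$. It is also open, since every path of $H$ has one of them on each side. The preimage of each component of $Y$ is connected, so the $D_S$ tile $X$.

**Step 3: Making the faces thin.** Fix a direction parallel to no side. Let each side be *hosted* by the adjacent tile lying below it with respect to this direction. Every tile hosts at least one side.

Let $S$ host $s$, and let $y_s$ lie halfway between the barycenter of $S$ and the midpoint of $s$. Let $I_s$ be the segment from $y_s$ through that midpoint, prolonged by a small fixed fraction of $\operatorname{diam}S$. Write $B_s=B(y_s,\sigma(y_s))$.

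The connected family $\mathcal Q(I_s\cup B_s)$ has squares both inside and outside $D_S$. Among those inside, let $\mathcal C_s$ be the component containing $\mathcal Q(B_s)$. One of its squares has an edge $e_s$ on $\partial D_S$, necessarily on the copy of $s$. For $\kappa$ small, the families $\mathcal C_s$ of the sides hosted by $S$ are disjoint. We now fix $\kappa$. By (H2),
$$\sum_{Q\in\mathcal C_s}w_Q\gtrsim|S|. \tag{3.5}$$

Choose a spanning tree of each $\mathcal C_s$. Extend these trees to a spanning forest of the squares of $D_S$, with one tree for each hosted side. Draw the tree of $s$ by joining centers of squares through midpoints of edges, and connect it to the midpoint of $e_s$. Let the *finger* $N_s$ be a thin regular neighborhood of this tree in $D_S$. It is a disc that meets $\partial D_S$ in an arc of $e_s$.

Transfer every finger to the face on the other side of $e_s$. This gives a new tiling of $X$ by closed Jordan domains $P_S$, with the same combinatorics as before. The new copy $\gamma_s$ of $s$ runs around $N_s$, so it passes through every square of $\mathcal C_s$.

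Give $\gamma_s$ the measure with density $w_Q/\ell(Q)$ with respect to arclength, using either adjacent square along a mesh edge. By (3.4) and (3.5), its mass is comparable to $|S|$. Define $v:\gamma_s\to s$ to have constant speed with respect to this measure. Then
$$|\partial_\tau v|\approx\frac{w_Q}{\ell(Q)\operatorname{diam}S}\quad\text{on }\partial P_S\cap Q, \tag{3.6}$$
where $\partial_\tau$ is the tangential derivative. It remains to extend $v$ to each face $P=P_S$.

**Step 4: Bands.** Cut $P$ along the following disjoint cross-cuts.

- Each finger belonging to $P$ is cut along the mesh edges that it crosses, including the edge by which it is attached.
- For each mesh edge $e$ of $D_S$ not crossed by the forest of $D_S$, take an arc that crosses $e$ and runs through the adjacent squares until it hits the fingers in them. If $e\subset\partial D_S$, the arc starts on $e$, away from any finger attached there.

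Each resulting *piece* lies in a single square or in the squares around a single mesh vertex. By adding a bounded number of cross-cuts to each piece, we arrange that every piece borders $k\le3$ cross-cuts and $k$ arcs of $\partial P$. In each piece draw a *star* with $k$ *legs*, running from an interior *center* to one point in each of these arcs. For $k=1$ the star is a slit.

The stars cut $P$ into *bands*, one around each cross-cut. When opened along the slits, a band is a quadrilateral. It has two *ends* on $\partial P$ and two *banks*. Each bank consists of two legs of one star, or of the same leg twice if that star is a slit.

The pieces form a tree, which we root at a piece with $k=1$. Every band then has an outer bank, facing the root, and an inner bank. It has at most two *children*, namely the other bands along the star of its inner bank.

All curves in Steps 3 and 4 can be chosen polygonal, by a fixed rule depending only on local data. These data are the arrangement of the nearby squares, and which of their edges belong to $H$ or are crossed by the forests. Up to similarity they take finitely many values. Hence the bands have finitely many shapes, and each is comparable in size to the squares it meets.

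Give a band $B$ the mass $a_B=w_Q|B|/|Q|$, where $Q$ is any square meeting it. Every square of $D_S$ meets a band of $P$. By (3.4) and (3.5),
$$\Lambda:=\Big(\sum_{B\subset P}a_B\Big)^{1/2}\approx\operatorname{diam}S .$$

**Step 5: Drawing a face.** We first draw $P$ in the square $R=[0,\Lambda]^2$. The *arch* of a rectangle $[0,\xi]\times[y_1,y_2]$ is the union of its bottom, right and top sides.

We assign to each band $B$ a rectangle of this form, whose area $\bar a_B$ is the total mass of $B$ and its descendants. The root band receives $R$. Given the rectangle of $B$, choose $t_B\in(0,(y_2-y_1)/2]$ such that the *inner rectangle*
$$[0,\xi-t_B]\times[y_1+t_B,\,y_2-t_B]$$
has area $\bar a_B-a_B$. If $B$ has no children, the inner rectangle is a segment. If it has one child, the child receives the inner rectangle. If it has two, divide the inner rectangle by a horizontal segment according to their total masses. The children are placed in their order along $\partial P$, starting from the foot of the root slit.

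The inequality $\xi\ge(\Lambda+y_2-y_1)/2$ is inherited at each step, so all widths lie in $[\Lambda/2,\Lambda]$. Since $a_B=t_B(2\xi+y_2-y_1-2t_B)$, it follows that
$$t_B\approx a_B/\Lambda. \tag{3.7}$$
The *corridor* of $B$ is the region between its rectangle and its inner rectangle. It has area $a_B$, and the corridors tile $R$.

The star of the inner bank of $B$ is drawn as the arch of the inner rectangle, together with the dividing segment if there is one. Its center is the right endpoint of the dividing segment, or else the midpoint of the right side. The two sides of the root slit are drawn as the two halves of the arch of $R$. All legs so drawn have length between $\Lambda/2$ and $2\Lambda$. The corridors are attached to one another along these legs exactly as the bands are.

For $0\le\tau\le t_B$, the arch of $[0,\xi-\tau]\times[y_1+\tau,y_2-\tau]$ has length
$$l(\tau)=2\xi+y_2-y_1-4\tau\approx\Lambda.$$
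Parametrize it at constant speed by $\zeta_1\in[0,1]$. On each of its three parts, the Jacobian with respect to $(\zeta_1,\tau)$ equals $l(\tau)$. Replace $\tau$ by $\zeta_2=a_B^{-1}\int_0^\tau l$. We obtain a parametrization $\psi_B$ of the corridor by the unit square, with
$$|\det\nabla\psi_B|=a_B,\qquad|\partial_1\psi_B|\approx\Lambda,\qquad|\partial_2\psi_B|\lesssim t_B\lesssim\Lambda .$$
Its speed along the two ends is comparable to $t_B$.

By Lemma 3.5, the opened band has a parametrization $\phi_B$ by the unit square with constant Jacobian. After rescaling by $\ell(Q)^{-1}$, it is uniformly bi-Lipschitz. We choose it to have constant speed on each end and each leg, and to reach the two centers at the same parameter values as $\psi_B$. These values lie in $[1/5,4/5]$, so the constants remain uniform.

The maps $\psi_B\circ\phi_B^{-1}$ send every leg to its drawn copy at constant speed. They therefore fit together into a homeomorphism $g$ from $P$, opened along the root slit, onto $R$. On $B$,
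$$|\nabla g|\lesssim\Lambda/\ell(Q),\qquad|\det\nabla g|=a_B/|B|\approx w_Q/|Q|.$$

Now glue the two halves of the arch of $R$ to each other. The result is a polygonal disc $\widehat R$ of a fixed shape, and $g$ is a homeomorphism $P\to\widehat R$. By (3.7), the speed of $g$ along $\partial P$ is comparable to the speed (3.6) of $v$. Hence $v\circ g^{-1}:\partial\widehat R\to\partial S$ is uniformly bi-Lipschitz. By Lemma 3.5 it extends to a uniformly bi-Lipschitz map $\Theta:\widehat R\to S$ with constant Jacobian. Set $v=\Theta\circ g$ on $P$.

This defines a homeomorphism $v:X\to Y$. It preserves orientation by Step 2, and it satisfies
$$|\nabla v|\lesssim\frac{\sigma\circ f}{\ell(Q)},\qquad\det\nabla v\approx\frac{w_Q}{|Q|},\qquad|v-f|\lesssim\sigma\circ f .$$
The first two bounds give (3.2), by (3.1) and Step 1. The third shows that $v$ extends continuously by $f$ outside $X$. This completes the compressible case.

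**Step 6: The incompressible case.** Here $a_B=|B|$, so $v$ has the constant Jacobian $|S|/|P_S|$ on $P_S$. It pushes Lebesgue measure to the density $|P_S|/|S|\approx1$ on $S$. By (H3),
$$|P_S|-|S|=\sum_{S'}\Big(|P_S\cap f^{-1}(S')|-|P_{S'}\cap f^{-1}(S)|\Big)+\sum_{S'}c_{SS'}.$$
The terms are antisymmetric and are $O(|S|)$. They vanish unless $S'$ is within two steps of $S$. Routing through common neighbors, we may write $|P_S|-|S|$ as a sum of antisymmetric fluxes of size $O(|S|)$ across the sides of $S$.

Triangulate each tile from its barycenter. For every side, use Lemma 3.5 to move the fraction $1/N$ of its flux between the two adjacent triangles. Then use the same lemma to make the density constant within each tile. Repeat this $N$ times. For a large universal $N$, all intermediate densities are comparable to $1$, and the final density is $1$.

The resulting homeomorphism of $Y$ and its inverse have uniformly bounded gradients, and points move by a bounded number of tiles. Composing it with $v$ preserves the bounds above and gives $\det\nabla v=1$. ∎

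## 4 $\Gamma$-convergence of elastic energies

### 4.1 $\Gamma$-convergence

Let $W_j$ be energy densities with the same constants $\alpha,\beta$, and let $E_j$ be their functionals. For $A\in\mathbb D$ and a square $Q\subset\Omega$, set
$$m_j(A,Q)=\inf\Big\{\int_QW_j(x,\nabla\varphi)\,dx:\ \varphi\in W^{1,p}(Q;\mathbb R^2),\ \varphi(x)=Ax\text{ near }\partial Q\Big\}.$$
Let $m^+$ and $m^-$ be the upper and lower limits of $m_j$ as $j\to\infty$.

**Theorem 4.1.** *A subsequence of $E_j$ $\Gamma$-converges in $L^p(\Omega;\mathbb R^2)$ to the functional of a Carathéodory density $W_\infty$ satisfying (2.1). Along this subsequence,*
$$W_\infty(x,A)=\limsup_{r\to0}\frac{m^+(A,Q_r(x))}{r^2}=\limsup_{r\to0}\frac{m^-(A,Q_r(x))}{r^2},\qquad A\in\mathbb D. \tag{4.1}$$
*Recovery sequences for $u$ can be chosen equal to $u$ near $\partial\Omega$.*

*Proof.* Pass to a subsequence along which $m_j(A,Q)$ converges for all rational squares $Q$ and all $A$ in a countable dense subset of $\mathbb D$.

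Let $\mathcal K\subset\mathbb D$ be compact and $\delta>0$. If $A,A'\in\mathcal K$ are close enough, depending on $\delta$, then Proposition 3.3 joins $A'x$ in $(1-5\delta)Q$ to $Ax$ near $\partial Q$. Hence, for every square $Q'\subset(1-5\delta)Q$,
$$m_j(A,Q)\le m_j(A',Q')+C_{\mathcal K}|Q\setminus Q'|. \tag{4.2}$$
Apply (4.2) twice, with an intermediate rational square and an intermediate matrix from the dense set. This gives
$$m^+(A,Q)\le m^-(A,(1-20\delta)Q)+C_{\mathcal K}\,\delta|Q|.$$
So the two expressions in (4.1) agree. We take them as the definition of $W_\infty$, and set $W_\infty=\infty$ outside $\mathbb D$.

By (4.2), $W_\infty(x,\cdot)$ is continuous. It is Borel in $x$, since $m_j(A,Q_r(x))$ is upper semicontinuous in $x$ and rational $r$ suffice in (4.1). The upper bound in (2.1) follows by testing with $Ax$. The lower bound follows from Jensen's inequality, because $\nabla\varphi$ and $\det\nabla\varphi$ have averages $A$ and $\det A$.

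Denote the functional of $W_\infty$ by $E_\infty$. The $\Gamma$-convergence follows from Propositions 4.2–4.4. ∎

**Proposition 4.2 (Infinity case).** *If $u_j\to u$ in $L^p$ and $\sup_jE_j[u_j]<\infty$, then $u$ has finite energy and $u_j\to u$ locally uniformly.*

*Proof.* The sequence converges weakly in $W^{1,p}$, and locally uniformly by Lemma 2.3. The Jacobians are non-negative, so they converge weakly in $L^1_{\rm loc}$, also when $p=2$ [Mül90]. Since $\Phi$ is a convex, lower semicontinuous function of $(F,\det F)$, we get $\int\Phi(\nabla u)\le\liminf_j\int\Phi(\nabla u_j)$. ∎

**Proposition 4.3 (Upper bound).** *If $u$ has finite energy, then there are $u_j\to u$, equal to $u$ near $\partial\Omega$, with $\limsup_jE_j[u_j]\le E_\infty[u]$.*

*Proof.* Let $g(x)=W_\infty(x,\nabla u(x))$ and fix $\varepsilon>0$. Choose a compact $\mathcal K\subset\mathbb D$ with $\int_{\{\nabla u\notin\mathcal K\}}\Phi(\nabla u)<\varepsilon$, and then a small $\delta>0$. Let $a_x$ be the first-order Taylor polynomial of $u$ at $x$.

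For a.e. $x$ with $A=\nabla u(x)\in\mathcal K$, every sufficiently small square $Q=Q_r(x)$ satisfies
$$|u-a_x|\le\eta r\ \text{ on }Q,\qquad\operatorname{diam}u(Q)<\varepsilon,\qquad\langle|\Phi(\nabla u)-\Phi(A)|\rangle_Q\le\delta,$$
$$m^+(A,(1-5\delta)Q)\le\int_Q(g+\varepsilon).$$
By Vitali's theorem, there are finitely many disjoint such squares, compactly contained in $\Omega$, outside of which $\int\Phi(\nabla u)<2\varepsilon$.

In each of them use Proposition 3.3 to replace $u$ by a map equal to $a_x$ on $(1-5\delta)Q$ and to $u$ near $\partial Q$. Then insert in $(1-5\delta)Q$ an almost-minimizer for $m_j$, translated to match $a_x$. The resulting maps $u_j$ satisfy $|u_j-u|\le\varepsilon$ by Lemma 2.3, and
$$\limsup_jE_j[u_j]\le E_\infty[u]+\varepsilon|\Omega|+C_{\mathcal K}\,\delta|\Omega|+2\beta\varepsilon .$$
Let $\delta\to0$, then $\varepsilon\to0$, and take a diagonal sequence. ∎

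**Proposition 4.4 (Lower bound).** *If $u_j\to u$ in $L^p$, then $\liminf_jE_j[u_j]\ge E_\infty[u]$.*

*Proof.* We may assume that the energies converge to a finite limit, and that the measures $\mu_j=W_j(x,\nabla u_j)\,dx$ converge weakly-$*$ to $\mu$. Proposition 4.2 then applies.

Let $x$ be a point at which $u$ is differentiable, $A=\nabla u(x)\in\mathbb D$, and $\mu$ has a finite density $\mu'(x)$. Almost every point is of this kind. Fix $\delta$. For small $r$ and then large $j$, we have $|u_j-a_x|\le\eta r$ on $Q=Q_r(x)$. Proposition 3.3 joins $u_j$ to $a_x$ near $\partial Q$. By (2.1),
$$m_j(A,Q)\le\mu_j(Q)+C_A\,\mu_j\big(Q\setminus(1-5\delta)Q\big).$$
Letting $j\to\infty$ and then $r\to0$ gives $W_\infty(x,A)\le(1+10C_A\delta)\,\mu'(x)$. Let $\delta\to0$ and integrate over $x$. ∎

### 4.2 Identification of the limit

Let $K=Q_1(0)$. The quasiconvex envelope of $W$ is defined by the classical formula
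$$QW(x,A)=\inf\Big\{\int_KW(x,A+\nabla\varphi(y))\,dy:\ \varphi\in W^{1,\infty}_0(K;\mathbb R^2)\Big\}.$$
The density $W$ is *quasiconvex* if $W(x,\cdot)=QW(x,\cdot)$ for a.e. $x$.

**Theorem 4.5 (Relaxation and stability).** *Let $W_j$ and $W$ be Carathéodory densities satisfying (2.1). Assume that for every compact $\mathcal K\subset\mathbb D$,*
$$\sup_{F\in\mathcal K}|W_j(\cdot,F)-W(\cdot,F)|\to0\quad\text{in measure.}$$
*Then $E_j$ $\Gamma$-converges to the functional with density $QW$. In particular, this functional is the relaxation of the functional of $W$, and the latter is lower semicontinuous if and only if $W$ is quasiconvex.*

*Proof.* By the Urysohn property, it suffices to show that $W_\infty=QW$ for every subsequence given by Theorem 4.1.

Let $x$ be a Lebesgue point of the $C(\{\Phi\le t\})$-valued map $y\mapsto W(y,\cdot)$, for every $t\in\mathbb N$. Fix $A\in\mathbb D$. Choose $r_k\to0$ and then $j_k\to\infty$ so that
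$$r_k^{-2}\,m_{j_k}(A,Q_{r_k}(x))\to W_\infty(x,A),$$
and so that $\widetilde W_k(y,F)=W_{j_k}(x+r_ky,F)$ converges to $W(x,F)$ in measure in $y\in K$, locally uniformly in $F\in\mathbb D$. Whenever $\Phi(\nabla\psi_k)$ is equi-integrable, (2.1) then gives
$$\int_K\big|\widetilde W_k(y,\nabla\psi_k)-W(x,\nabla\psi_k)\big|\,dy\to0. \tag{4.3}$$

Take $\psi_k$ to be a fixed Lipschitz test map of finite energy, which after rescaling we may assume to be affine near $\partial K$. Then (4.3) gives $W_\infty(x,A)\le QW(x,A)$.

Conversely, let $\varphi_k$ be almost-minimizers of the rescaled cell problems, extended by $Ay$. Apply Corollary 3.2 to $A^{-1}\varphi_k$, and multiply the resulting maps by $A$ to obtain $\psi_k$. These are Lipschitz, equal to $Ay$ outside $(1+o(1))K$, and equal to $\varphi_k$ outside sets of vanishing measure. By equi-integrability and (4.3),
$$\int_K\widetilde W_k(y,\nabla\varphi_k)\ge\int_K\widetilde W_k(y,\nabla\psi_k)-o(1)=\int_KW(x,\nabla\psi_k)-o(1)\ge QW(x,A)-o(1).$$
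Hence $W_\infty=QW$.

The relaxation statement is the case $W_j=W$. If the functional of $W$ is lower semicontinuous, then $\int_\Omega QW(x,A)\,dx=\int_\Omega W(x,A)\,dx$ for every $A\in\mathbb D$. Since $QW\le W$ and both are continuous in $A$, the density $W$ is quasiconvex. The converse is immediate. ∎

**Theorem 4.6 (Homogenization).** *Let $W(\omega,x,F)$ be a jointly measurable random Carathéodory density on $\mathbb R^2$ that satisfies (2.1) and is stationary under an ergodic action of $\mathbb Z^2$. Periodic densities are a special case. Almost surely, as $\varepsilon\to0$, the functionals with densities $W(\omega,x/\varepsilon,F)$ $\Gamma$-converge to the functional with the deterministic density*
$$W_{\rm hom}(A)=\lim_{R\to\infty}\frac1{R^2}\inf\Big\{\int_{Q_R(0)}W(\omega,x,\nabla\varphi)\,dx:\ \varphi(x)=Ax\text{ near }\partial Q_R(0)\Big\}.$$
*This density is continuous on $\mathbb D$ and satisfies (2.1).*

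*Proof.* Fix $A\in\mathbb D$, and let $m(\omega,A,V)$ be the corresponding infimum on a bounded open set $V$. It is stationary, subadditive in $V$, and bounded by $\beta\Phi(A)|V|$.

It is also measurable in $\omega$. Indeed, the finite-energy test maps are separable for the $W^{1,p}$ distance plus the $L^1$ distance of $\Phi(\nabla\varphi)$, and the energy is continuous for this metric.

The subadditive ergodic theorem [DM86, LM02] gives, almost surely, $\varepsilon^2m(\omega,A,Q/\varepsilon)\to|Q|\,W_{\rm hom}(A)$ for all squares $Q$. By (4.2), $W_{\rm hom}$ is continuous. Using a countable dense set of matrices, (4.1) shows that almost surely every subsequential limit density equals $W_{\rm hom}$. ∎

We now return to converging body manifolds. For simplicity, let the limit body be $\overline\Omega$ with a uniformly elliptic metric $\mathfrak g$. Identify each $\mathcal M_j$ with $\overline\Omega$ through the morphisms that realize the convergence.

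**Corollary 4.7.** *Let $\mathcal W$ be a continuous, isotropic, compressible density. If $\mathcal M_j\to\mathcal M$ uniformly or in the mean, in the sense of [KM16], then the elastic energies of $\mathcal M_j$ $\Gamma$-converge to*
$$u\mapsto\int_\Omega Q\mathcal W(\nabla u\,\mathfrak g^{-1/2})\,d\mathrm{Vol}_{\mathfrak g}.$$
*If the morphisms are only assumed to be uniformly bi-Lipschitz, then a subsequence $\Gamma$-converges to an integral functional with the same type of growth.*

*Proof.* The pulled-back metrics $\mathfrak g_j$ are uniformly elliptic. So the densities (2.2) with $P_j=\mathfrak g_j^{-1/2}$ satisfy (2.1) uniformly, and Theorem 4.1 applies. Under either mode of convergence, $P_j\to\mathfrak g^{-1/2}$ in measure, so Theorem 4.5 applies. Finally, quasiconvexification commutes with right multiplication by a fixed matrix. ∎

### 4.3 Convergence of minimizers

**Proposition 4.8.** *Let $u_0$ have finite energy, and impose $u=u_0$ on a part of $\partial\Omega$ of positive length. In each of the results above, the constrained infima of $E_j$ converge to the constrained minimum of the limit functional. Almost-minimizers subconverge to minimizers. In particular, the functional of every quasiconvex Carathéodory density satisfying (2.1) has a minimizer.*

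*Proof.* Almost-minimizers are bounded in $W^{1,p}$, by (2.1) and the Poincaré inequality. The boundary condition passes to weak limits, and the recovery sequences of Theorem 4.1 preserve it. The usual comparison of the upper and lower bounds gives the claim. ∎

## 5 Discussion

We have shown that, in two dimensions, the class of energies with physical growth (2.1) is closed under $\Gamma$-convergence, and that the limits are given by the classical formulas.

**Forces and non-interpenetration.** Body forces are continuous perturbations and may be added. One may also require configurations to be one-to-one almost everywhere. This constraint passes to locally uniform limits by the degree formula of Section 2.3. The recovery sequences preserve it, since they modify $u$ only inside squares and leave the boundary values, and hence the degrees, unchanged.

**Applications to defects.** The surfaces with increasingly dense edge-dislocations considered in [KM16] converge in the mean, so Corollary 4.7 applies to them. For isotropic materials the limit depends only on the limit metric, and not on the torsion. This conclusion of [KM16] therefore persists for physical energies. For anisotropic materials the frame field enters the density (2.2), as in [EKM19], and Theorem 4.5 applies whenever the frames are uniformly elliptic and converge in measure.

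**The role of the hypotheses.** The condition $p\ge2$ cannot be dropped. For $p<2$, cavitation makes lower semicontinuity fail even for polyconvex densities [BM84]. The upper bound in (2.1) is used to estimate the energy of the redrawn map. The planarity of the body is used throughout Section 3.4.

**Open questions.**

1. Do these results hold in three dimensions for $p\ge3$? Our construction relies on the fact that a bounded subdivision of a planar mesh can be drawn with prescribed areas, and we know of no three-dimensional analogue. For the neo-Hookean exponent $p=2$ in three dimensions, a Lavrentiev phenomenon was exhibited in [BHMR26].
2. Can growth functions that couple the stretch and the Jacobian, such as $|F|^2+|F|^2/\det F$, be treated? This would require the two estimates in (3.2) to involve the same local averages.
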